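\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\demo}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\rem}{\medskip\noindent{\sc Remark. }}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Subcritical Transition for an Open Set of\\ Zonal Flows on a Rotating Surface
\footnote{Math Subject Classification: 35Q31, 76E20, 76E30.
{\it Key words.} Euler equation, zonal flow, critical layer, subcritical instability.}}
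\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider zonal solutions to the 2D Euler equation on a rotating convex surface of revolution, in the range where linear stability holds and Arnold's criterion fails. For each such surface and each rotation rate, we find an open set of smooth zonal flows for which the linearized evolution is uniformly bounded, while arbitrarily small perturbations of the vorticity grow to a fixed size. Thus linear stability does not imply nonlinear stability, even generically. The growth is algebraic and nearly self-similar, and each of these flows emits an ancient solution. In the presence of a viscosity $\nu$, a perturbation of the vorticity of size $\nu^{1/2}$ in $L^2$ suffices for a transition of size independent of $\nu$. The proof rests on a derivation, uniform over infinitely many scales, of the cubic amplitude equation of critical layer theory.
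\end{abstract}

\noindent{\bf Contents}

\noindent 1. Introduction

1.1. Main result

\noindent 2. Potential vorticity staircases

2.1. Coordinates and norms

2.2. Staircases with an embedded Rossby wave

2.3. Perturbations of a staircase

\noindent 3. Linear theory

3.1. The Rayleigh operator

3.2. A conserved quadratic form

3.3. Linear stability

\noindent 4. Nonlinear estimates

4.1. Initial data

4.2. Estimates in the critical layers

4.3. Estimates away from the critical layers

4.4. The amplitude equation

\noindent 5. Self-similar growth

5.1. Linearization about the self-similar amplitude

5.2. Nonlinear instability

\noindent 6. Appendix: Roots of the characteristic functions

6.1. Explicit formulas

6.2. Location of the roots

\section{Introduction}\label{c1}

Let $M\subset\RR^3$ be a smooth compact surface of revolution about the $x_3$-axis, with positive Gauss curvature. In the notation of Taylor \cite{T}, ideal flow on $M$ under the Coriolis force obeys
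\begin{equation*}
\frac{\pa u}{\pa t}+\nabla_uu=\Omega\chi Ju-\nabla p,\qquad \operatorname{div}u=0.
\tag{1.1}
\end{equation*}
Here $J$ is rotation by $90^\circ$, and $\chi$ is the third component of the outward unit normal. If $u=J\nabla f$ and $w=\Delta f$, the potential vorticity $q=w-\Omega\chi$ is carried by the flow. Let $y$ be the area coordinate on $M$, called $\xi$ in \cite{T}. Each zonal stream function $f(y)$ gives a stationary solution $u_*$, with vorticity $w_*$. We write $U=-f'$ for its angular velocity and $\beta=w_*'-\Omega\chi'$ for its potential vorticity gradient.

There are two standard tests for the stability of $u_*$. If $\beta$ never vanishes, Arnold's method \cite{A} shows that $u_*$ is Lyapunov stable in $H^1(M)$; see \cite{CaM} for the sphere and Theorem 4.1.1 of \cite{T} in general. The second test is linear. The flow is {\it linearly stable} if the linearized vorticity equation $\pa\zeta/\pa t=\Gamma\zeta$ defines a uniformly bounded group on $L^2$. An unstable eigenvalue of $\Gamma$ leads to nonlinear instability (\cite{BGS}, \cite{L}, and, on the sphere, \cite{CGLZ}).

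Between the two tests there is a gap. In the appendix to \cite{T}, Marzuola and Taylor found numerically that unstable eigenvalues disappear well before the rotation is fast enough for Arnold's method to apply. Constantin, Germain, Lin and Zhu \cite{CGLZ} proved this for the 3-jet, and located the critical rotation rates. The jets observed on Jupiter violate the condition on $\beta$, so one would like to know whether a flow in the gap is actually stable. This suggests three questions.

\medskip\noindent
(A) Does linear stability imply nonlinear stability, at least for generic zonal flows?

\medskip\noindent
(B) If it does not, by what mechanism, and at what rate, does a perturbation grow?

\medskip\noindent
(C) How large must the perturbation be in order to survive a small viscosity?

\medskip
We show that the answer to (A) is no, and we take up (B) and (C) for the resulting flows. For (C) we use the Navier--Stokes equation, with the steady force that keeps $u_*$ stationary:
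\begin{equation*}
\frac{\pa q}{\pa t}+\nabla_uq=\nu\Delta(w-w_*).
\tag{1.2}
\end{equation*}
At $\nu=0$ this is equivalent to (1.1).

\subsection{Main result}\label{c1s1}

\begin{theorem}\label{main}
Let $M$ be as above, and let $\Omega_0\in\RR$. There is a set $\mathcal U$ of pairs $(f,\Omega)$, with $f$ smooth and zonal, which is open in the topology of $C^{10}\times\RR$ and contains pairs with $\Omega=\Omega_0$, such that the following holds. For each $(f,\Omega)\in\mathcal U$ there are $C,d_0>0$ with these properties.

{\rm (i)} We have $\|e^{t\Gamma}\|_{L^2\to L^2}\le C$ for all $t\in\RR$.

{\rm (ii)} For each small $\rho>0$ there is a smooth initial vorticity $w_0$, with $w_0-\Omega\chi$ a rearrangement of $w_*-\Omega\chi$, and
\beq
\|w_0-w_*\|_{L^2}\le C\rho,\quad \|w_0-w_*\|_{L^\infty}\le C\rho^{2/3},\quad \|\nabla(w_0-w_*)\|_{L^\infty}\le C,
\label{1.1.1}
\eeq
such that, for every $\nu\in[0,\rho^2]$, the solution to {\rm (1.2)} satisfies
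\beq
\sup_{0\le t\le C\rho^{-2/3}}\|u(t)-u_*\|_{L^2}\ge d_0.
\label{1.1.2}
\eeq

{\rm (iii)} There is a solution to {\rm (1.1)} with bounded vorticity such that, for $t\le -C$,
\beq
\|w(t)-w_*\|_{L^2}\le C|t|^{-3/2},\qquad C^{-1}|t|^{-3}\le\int_{2t}^t\|u(s)-u_*\|_{L^2}^2\,ds\le C|t|^{-3}.
\label{1.1.3}
\eeq
\end{theorem}

The initial velocities in (ii) tend to $u_*$ in $C^{1,\alpha}$ for each $\alpha<1$, and the departure is seen in the energy norm. In particular, $u_*$ is unstable in $H^1$, the norm of Arnold's theorem. Since $\mathcal U$ is open, a fixed profile $f$ behaves this way for an interval of rotation rates. Reversing time and longitude in (iii) gives nonstationary solutions whose vorticity converges strongly to $w_*$ as $t\to+\infty$.

Here is the mechanism. The flow carries a Rossby wave, whose phase speed equals $U$ at two latitudes where $\beta$ has opposite signs. One of these critical layers feeds the wave, and the other absorbs it. Absorption wins, so the wave is linearly damped. However, the absorbing layer saturates faster. The amplitude $a(t)$ of the wave obeys, up to errors,
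\beq
\ep^{-1}\dot a+\mu a=\lambda N[a],\qquad
N[a](t)=\iint\limits_{s_2<s_1<t}(t-s_1)^2a(s_1)a(s_2)\overline{a(s_1+s_2-t)}\,ds_2\,ds_1,
\label{1.1.4}
\eeq
with $\mu,\lambda>0$. The equation $\mu a=\lambda N[a]$ has a solution $At^{-2}$, for $t<0$. Both of its sides scale in the same way, so there is no amplitude below which damping prevails. The critical layers have width $|t|^{-1}$.

Equation \eqref{1.1.4} is not new. Equations of this type were derived formally by Hickernell \cite{H} for critical layers on the $\beta$-plane, and this kernel was found by Berk, Breizman and Pekker \cite{BBP} for plasma waves. Those authors studied a blow-up of order $|t|^{-5/2}$, in which the term $\mu a$ is negligible. Growth in linearly stable plasmas was predicted by Dupree \cite{D}, and was studied with a finite amplitude threshold in \cite{BBC}. See \cite{BP} for related formal theory for jets.

Among rigorous works, \cite{LZ} shows that inviscid damping near Couette flow fails for rough perturbations, and \cite{DM} obtains growth of high norms. Couette flow is nevertheless stable in the norms of Theorem \ref{main}. For viscous Couette flow, vorticity of size $c\nu^{1/2}$ in a space close to $L^2$ is known to decay \cite{MZ}, and somewhat larger data can be transiently amplified \cite{LMZ}. Part (ii), with $\rho=\nu^{1/2}$, gives a departure of order one at this same exponent.

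We do not prove a matching viscous stability result, and we do not show that Arnold's condition is necessary for stability. Also, the Legendre flows studied in \cite{T} and \cite{CGLZ} are not covered, since for them $\beta$ is a function of $U$.

The paper is arranged as follows. In \S\ref{c2} we describe the flows, which are perturbations of potential vorticity staircases. In \S\ref{c3} we construct a quadratic form that controls the vorticity outside the critical layers, and prove linear stability. In \S\ref{c4} we derive \eqref{1.1.4}. The errors must be small on all the time scales between $\rho^{-2/3}$ and $1$, and no loss is affordable. We work with vorticity in $L^2$ only, and use a velocity averaging estimate in the spirit of DiPerna and Lions \cite{DL}. In \S\ref{c5} we show that the growth $At^{-2}$ is stable under these errors, using a calculation carried out in \S\ref{c6}.

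\section{Potential vorticity staircases}\label{c2}

A staircase is a zonal flow whose potential vorticity is monotone, and constant on certain bands. Such flows are a standard model for planetary jets \cite{DMc}. After fixing notation in \S\ref{c2s1}, we single out in \S\ref{c2s2} the staircases we need, and show that they exist. In \S\ref{c2s3} we state the result on their perturbations from which Theorem \ref{main} follows.

\subsection{Coordinates and norms}\label{c2s1}

Let $x$ be longitude, and let $y\in[y_-,y_+]$ be the area coordinate. The metric is $g^{-1}dy^2+g\,dx^2$, and
\beq
\Delta=\pa_yg\pa_y+g^{-1}\pa_x^2,\qquad \beta=-(gU)''-\Omega\chi'.
\label{2.1.1}
\eeq
The function $g(y)$ is smooth, with simple zeros at $y_\pm$, and $-g''/2$ is the Gauss curvature. Smooth zonal functions on $M$ are the same as smooth functions of $y$ (\cite{T}, \S3.5).

Set $G=(-\Delta)^{-1}$, annihilating constants, and $\{\phi,\zeta\}=\phi_x\zeta_y-\phi_y\zeta_x$. Put $\zeta=w-w_*$ and $\phi=G\zeta$. In a frame turning with constant angular velocity $U-V$, equation (1.2) reads
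\beq
\pa_t\zeta+V\zeta_x=\beta\phi_x+\{\phi,\zeta\}+\nu\Delta\zeta.
\label{2.1.2}
\eeq
Smooth data give global smooth solutions (see \cite{T}, \S2.3, for $\nu=0$). In this frame the inviscid linearized equation is
\beq
\pa_t\zeta+\pa_x\cM\zeta=0,\qquad \cM=V-\beta G.
\label{2.1.3}
\eeq

We use the bilinear pairing $\langle\zeta,p\rangle=(2\pi)^{-1}\int\zeta p\,dx\,dy$, and write $\|\cdot\|$ for the associated $L^2$ norm. We expand $\phi=\sum\phi_k(y)e^{ikx}$, and let $\Delta_k,G_k,\cM_k$ be the restrictions of our operators to the $k$th mode. Set
\[
\|\phi_k\|_{1,k}^2=\int\bigl(g|\phi_k'|^2+k^2g^{-1}|\phi_k|^2\bigr)dy,\qquad
\tn{\phi}^2=\sum_k(1+|k|)\|\phi_k\|_{1,k}^2.
\]
For $k\ne0$, the norm dual to $\|\cdot\|_{1,k}$ is $\|\cdot\|_{-1,k}$, and the corresponding spaces are $H^{\pm1}_k$. We also set $\|\zeta\|_{-1}=\|\nabla G\zeta\|$. The Cauchy--Schwarz inequality gives $|k|\,\|\phi_k\|_{L^\infty}^2\le\|\phi_k\|_{1,k}^2$ and $\|\zeta_k\|_{-1,k}\le C|k|^{-1}\|\zeta_k\|$. Hence
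\beq
\|\phi_x\|_{L^\infty_yL^2_x}\le C\tn{\phi},\qquad \tn{G\zeta}\le C\|\zeta\|.
\label{2.1.4}
\eeq

\subsection{Staircases with an embedded Rossby wave}\label{c2s2}

Consider a smooth zonal flow $(f_0,\Omega_0)$, with associated functions $U_0$ and $\beta_0\ge0$. We assume there are $c_0\in\RR$ and an integer $m\ge1$ for which the following hold, with $V_0=U_0-c_0$.

\medskip\noindent
(S1) The zeros of $V_0$ lie in $(y_-,y_+)$ and are simple, and $\beta_0$ vanishes near each of them. We call them the critical latitudes.

\medskip\noindent
(S2) The Rayleigh equation $-\Delta_k\varphi=\beta_0\varphi/V_0$ has a nonzero solution in $H^1_k$ for $k=m$, and for no other $k\ge1$.

\medskip\noindent
(S3) There are critical latitudes $y_1,y_2$ with $0<|\varphi U_0'|(y_1)<|\varphi U_0'|(y_2)$.

\medskip\noindent
The solution $\varphi$ is unique up to a factor, and $\varphi e^{imx}$ is smooth on $M$. We take $\varphi$ real, with
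\beq
\int\beta_0\varphi^2V_0^{-2}\,dy=1.
\label{2.2.1}
\eeq

\begin{proposition}\label{p2.2.1}
For each $M$ and $\Omega_0$ there is a flow satisfying {\rm (S1)--(S3)}.
\end{proposition}

\demo
Let $U_\#$ solve $-(gU_\#)''=\delta_{y_0}$, with $gU_\#=0$ at $y_\pm$. On either side of $y_0$, it is a multiple of $|y-y_\pm|/g$. Since $g''<0$, we have $U_\#'>0$ for $y_-<y<y_0$, and $U'_\#<0$ for $y_0<y<y_+$. Let $s_1,s_2>0$ be the right and left limits of $|gU_\#'|$ at $y_0$. Then $s_1+s_2=1$, and $s_2\to1$ as $y_0\to y_+$. Fix $y_0$ so that $s_2>s_1$.

In the Mercator coordinate $\varrho=\int_{y_0}^ydy/g$, the Rayleigh equation at phase speed $c$ is
\beq
-\varphi_{\varrho\varrho}-\frac{g\beta_0}{U_0-c}\,\varphi=-k^2\varphi,\qquad\varrho\in\RR.
\label{2.2.2}
\eeq
For $U_\#$, the potential is a point mass. The solution for $k=m$ is $\varphi=e^{-m|\varrho|}$, with $c=U_\#(y_0)-1/(2m)$. For large $m$ there are exactly two critical latitudes, at $|\varrho|\sim1/(2ms_j)$. There $|\varphi U_\#'|$ tends to $s_je^{-1/(2s_j)}/g(y_0)$ as $m\to\infty$. This is increasing in $s_j$, so we can fix $m$ such that (S3) holds.

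Now take $\beta_0=\Lambda\beta_\#$, where $\beta_\#\ge0$ is smooth, has integral $1$, and is concentrated near $y_0$, and $\Lambda$ is large. Define $U_0$ by \eqref{2.1.1}. Then $U_0/\Lambda$ is close to $U_\#$, uniformly, and in $C^1$ away from $y_0$. Replace $c$ by $\Lambda c$ in \eqref{2.2.2}. For $c$ near the value above, the lowest eigenvalue is close to $-(U_\#(y_0)-c)^{-2}/4$, and the ground state is close to its limit. By continuity, that eigenvalue equals $-m^2$ for some nearby $c$.

Finally, the potential has bounded mass and short support. The quadratic form of \eqref{2.2.2} is therefore nonnegative on functions that vanish at $\varrho=0$. So there is no second negative eigenvalue, and (S2) holds.
\qed

\subsection{Perturbations of a staircase}\label{c2s3}

Fix a flow satisfying (S1)--(S3). For $\delta>0$, let $N_j=\{y:|V_0|<j\delta\}$; we use the same symbol for the corresponding bands in $M$. Choose $\delta$ so small that $\overline{N_6}$ avoids the poles, and $\beta_0=0$, $V_0'\ne0$ near $\overline{N_6}$. The operators
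\[
R^0_k(c)=\Bigl(-\Delta_k-\frac{\beta_0}{V_0-c}\Bigr)^{-1}:H^{-1}_k\to H^1_k
\]
are meromorphic in $|c|<6\delta$. For large $|k|$ they are uniformly bounded on $|c|\le5\delta$, by a Neumann series. By (S2) and \eqref{2.2.1}, after decreasing $\delta$, the only pole in $|c|\le5\delta$ is at $c=0$ for $|k|=m$, and
\beq
R^0_m(c)=-c^{-1}\varphi\otimes\varphi+\text{holomorphic}.
\label{2.3.1}
\eeq

We consider the flows
\beq
(f,\Omega)=(f_0+\ep f_1,\Omega_0+\ep\Omega_1),\qquad U=U_0+\ep U_1,\qquad\beta=\beta_0+\ep b.
\label{2.3.2}
\eeq
Let $\mathcal B$ be a set of pairs $(f_1,\Omega_1)$ that is bounded in $C^{10}\times\RR$, and for which
\beq
b\ge b_0>0\quad\text{outside }N_1,
\label{2.3.3}
\eeq
with $b_0$ fixed. Summing over all critical latitudes, define
\beq
\mu=\pi m\sum_j\frac{b\varphi^2}{|U_0'|}(y_j),\qquad
\lambda=2\pi m^5\sum_j\bigl(b\varphi^4|U_0'|\bigr)(y_j).
\label{2.3.4}
\eeq

\begin{theorem}\label{t2.3.1}
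Let $(f_1,\Omega_1)$ range over $\mathcal B$.

{\rm (a)} Given $\mu_1>0$, there is $\ep_0>0$ such that Theorem \ref{main}{\rm (i)} holds for \eqref{2.3.2} whenever $\mu\ge\mu_1$ and $0<\ep<\ep_0$.

{\rm (b)} Given $\lambda_0>0$, there is $\mu_0>0$ with the following property. For each $\mu_1\in(0,\mu_0)$ there is $\ep_0>0$ such that Theorem \ref{main}{\rm (ii), (iii)} hold for \eqref{2.3.2} whenever $\lambda\ge\lambda_0$, $\mu_1\le\mu\le\mu_0$ and $0<\ep<\ep_0$.
\end{theorem}

This implies Theorem \ref{main}. Indeed, by \eqref{2.1.1}, any smooth $b$ arises from some $f_1$ with $\Omega_1=0$. Choose $b$ positive outside $N_1$, with $b(y_1)<0<b(y_2)$, with $b=0$ at the other critical latitudes, and with $\mu=0$. By (S3), $\lambda>0$. Let $\mathcal B$ be a small ball about this $(f_1,0)$. For small $\mu_1$, the conditions $\mu_1<\mu<\mu_0$ define an open subset of $\mathcal B$ that contains pairs with $\Omega_1=0$. For fixed small $\ep$, its image under \eqref{2.3.2} is the set $\mathcal U$.

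\rem Since $\chi'>0$, decreasing $\Omega_1$ increases $b$ and $\mu$. So the profile $f$ stays linearly stable as $\Omega_1$ decreases, up to and beyond the point where Arnold's criterion applies.

\medskip
From now on we work in the frame for which $V=V_0+\ep V_1$, $V_1=U_1-c_1$, with
\beq
c_1=\int\frac{\beta_0\varphi^2}{V_0^2}\,U_1\,dy-\operatorname{PV}\int\frac{b\varphi^2}{V_0}\,dy.
\label{2.3.5}
\eeq
Constants $C$ depend on the staircase, on $\mathcal B$, and on $\lambda_0$. Constants $C_\ep$ may also depend on $\ep$ and $\mu_1$.

If $h(y)$ is supported in $\overline{N_6}$, we set $\tilde h(\eta)=\int he^{-i\eta V}dy$, separately on each component of $N_6$. Sums over components are understood. Using $V$ as a coordinate, we get
\beq
\|\tilde h\|_{L^2}\approx\|h\|,\qquad
\|h\|_{-1,k}^2\le C\int\frac{|\tilde h(\eta)|^2}{k^2+\eta^2}\,d\eta,\qquad k\ne0.
\label{2.3.6}
\eeq
Multiplication of $h$ by $e^{-isV}$ translates $\tilde h$ by $s$. Hence
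\beq
\int_{\RR}\|e^{-isV}h\|_{-1,k}^2\,ds\le C\|h\|^2.
\label{2.3.7}
\eeq

\section{Linear theory}\label{c3}

Inside the critical layers, the damping rate $\ep\mu$ provides stability. Outside them, we use the positivity of $\beta$, through a version of the wave action $\int\zeta^2/\beta$ that is localized in phase speed. This treats neutral modes, the poles, and the extrema of $U$ all at once. The resolvent estimates are in \S\ref{c3s1}, the localized action in \S\ref{c3s2}, and the proof of linear stability in \S\ref{c3s3}.

\subsection{The Rayleigh operator}\label{c3s1}

For $k\ne0$, set $R_k(c)=(-\Delta_k-\beta/(V-c))^{-1}$.

\begin{lemma}\label{l3.1.1}
Let $\mu\ge\mu_1$, and let $\ep$ be small. For $|c|\le5\delta$, $\Im c\ne0$ and $k\ne0$, we have $\|R_k(c)\|_{H^{-1}_k\to H^1_k}\le C_\ep$. If also $|c|\ge\delta/4$, then $\|R_k(c)-R^0_k(c)\|\le C\ep$.
\end{lemma}

\demo
On $N_6$, a product of two $H^1$ functions is H\"older continuous, and $V'\ne0$. Hence $|\int bpp'(V-c)^{-1}dy|\le C\|p\|_{1,k}\|p'\|_{1,k}$ for all $p,p'\in H^1_k$, uniformly in $c$. Thus
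\[
\frac{\beta}{V-c}-\frac{\beta_0}{V_0-c}=O(\ep)\quad\text{as a map }H^1_k\to H^{-1}_k.
\]
By \eqref{2.3.1}, a Neumann series gives the result unless $|k|=m$ and $|c|\le C\ep$. In that case we may assume $\Im c>0$. The operator is uniformly invertible on a complement of $\varphi$, and its Schur complement is
\[
-c+\ep\int\frac{\beta_0\varphi^2}{V_0^2}V_1\,dy-\ep\int\frac{b\varphi^2}{V-c}\,dy+O(\ep^2).
\]
The imaginary part of this is $-\Im c-\ep\mu/m+o(\ep)$, so its modulus is at least $\ep\mu/(2m)$.
\qed

\subsection{A conserved quadratic form}\label{c3s2}

Fix $\kappa\in C_0^\infty(\RR)$, equal to $1$ on $[-1.2\delta,1.2\delta]$ and supported in $[-1.8\delta,1.8\delta]$, such that $1-\kappa$ is the fourth power of a smooth real function. Set
\beq
W=\frac{1-\kappa(V)}{\beta}.
\label{3.2.1}
\eeq
By \eqref{2.3.3}, $W$ is smooth and nonnegative. It vanishes on $N_1$, it equals $1/\beta$ outside $N_2$, and $|W'|\le C_\ep W^{3/4}$.

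We use the formula of Helffer and Sj\"ostrand \cite{HS}. Let $\tilde\kappa$ be an extension of $\kappa$ to $\CC$, equal to $1$ for $|c|\le\delta/4$ and supported in $|c|\le1.9\delta$, with $\tilde\kappa(\bar c)=\overline{\tilde\kappa(c)}$ and $|\bar\pa\tilde\kappa|\le C|\Im c|^8$. Then $\kappa(v)=\pi^{-1}\int\bar\pa\tilde\kappa(c)(v-c)^{-1}dA(c)$. Define $K$ to be zero on zonal functions, and on the mode $k\ne0$ let
\beq
K=\frac1\pi\int\bar\pa\tilde\kappa(c)\,P(c)\,dA(c),\qquad P(c)=\frac1{V-c}R_k(c)\frac1{V-c}.
\label{3.2.2}
\eeq
Let $K^0$ be defined in the same way from $V_0$ and $R^0_k$. These operators are real and symmetric. Multiplication by $(V-c)^{-1}$ has norm at most $C|\Im c|^{-3}$ on $H^s(M)$, $|s|\le2$. Lemma \ref{l3.1.1} and the identity $R_k=G_k+G_k\beta(V-c)^{-1}R_k$ therefore give
\beq
\|K\|_{H^{-1}\to H^1}+\|K\|_{L^2\to H^2}\le C,\qquad\|K-K^0\|_{H^{-1}\to H^1}\le C\ep.
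\label{3.2.3}
\eeq

\begin{proposition}\label{p3.2.1}
The form $\cQ(\zeta)=\langle(W-K)\zeta,\zeta\rangle$ is conserved by \eqref{2.1.3}.
\end{proposition}

\demo
On a nonzero mode, $P(c)(\cM-c)=(V-c)^{-1}G$. Hence $K\cM=K_1+\kappa(V)G$, where $K_1=\pi^{-1}\int\bar\pa\tilde\kappa\,cP(c)\,dA$ is symmetric. Also $W\cM=WV-(1-\kappa(V))G$. So $(W-K)\cM=WV-G-K_1$ is symmetric. It commutes with the skew-symmetric operator $\pa_x$, and the result follows.
\qed

Fix $\theta\in C_0^\infty(N_3)$, with $0\le\theta\le1$ and $\theta=1$ near $\overline{N_2}$. Set $\ell=(1-\theta)\varphi/V_0$. To a real $\zeta$ of mean zero, with $\phi=G\zeta$, we associate
\beq
\sigma=\frac{\theta\zeta}{\ep},\quad\zeta^o=(1-\theta)\zeta,\quad a=\int\zeta_m\ell\,dy,\quad\Phi=2\varphi\Re(ae^{imx}),\quad r=\phi-\Phi.
\label{3.2.4}
\eeq
Thus $\sigma$ is the rescaled vorticity in the critical layers, and $\Phi$ is the Rossby wave. Note that $|a|\le C\|\zeta\|_{-1}$. Since $G_m(\beta_0\ell)=\varphi$, we have, for any $h(y)$,
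\beq
\int(\cM_mh)\ell\,dy=\int h\,(-\theta\varphi+\ep n)\,dy,\qquad n=V_1\ell-G_m(b\ell).
\label{3.2.5}
\eeq

\begin{lemma}\label{l3.2.2}
With $\mathcal E=\|\zeta\|_{-1}^2+\|\sigma\|_{-1}^2$ and $\cQ_+=\max(\cQ,0)$, we have
\begin{align}
\bigl|\langle K\zeta,\zeta\rangle-2|a|^2\bigr|&\le C\ep\mathcal E,\label{3.2.6}\\
\|\zeta^o+\Delta\Phi\|^2&\le C\cQ_+(\zeta)+C\ep\mathcal E.\label{3.2.7}
\end{align}
\end{lemma}

\demo
Since $\zeta=\zeta^o+\ep\sigma$, \eqref{3.2.3} gives $\langle K\zeta,\zeta\rangle=\langle K^0\zeta^o,\zeta^o\rangle+O(\ep\mathcal E)$. The function $\zeta^o/(V_0-c)$ is holomorphic in $|c|<2\delta$. So only the pole \eqref{2.3.1} contributes to $\langle K^0\zeta^o,\zeta^o\rangle$, and it contributes $|a|^2$ for each of $k=\pm m$. This proves \eqref{3.2.6}.

Let $O=M\setminus N_2$. With the normalized measure, \eqref{2.2.1} gives
\[
\int_O\frac1\beta\Bigl(\zeta^o-\frac{\beta\Phi}{V_0}\Bigr)^2
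=\int_O\frac{(\zeta^o)^2}{\beta}-4|a|^2+2|a|^2(1+O(\ep))\le\cQ(\zeta)+C\ep\mathcal E.
\]
Since $\beta\le C$ and $-\Delta\Phi=\beta_0\Phi/V_0$, we obtain \eqref{3.2.7}.
\qed

\subsection{Linear stability}\label{c3s3}

We prove Theorem \ref{t2.3.1}(a). Zonal functions are fixed by \eqref{2.1.3}, and $\cM_k=\cM_{-k}$ is real. So it suffices to bound $e^{-is\cM_k}$ on $L^2(dy)$, uniformly in $s\ge0$ and $k\ge1$.

Let $\zeta(s)=e^{-is\cM_k}h$ and $\phi=G_k\zeta$. Let $\gamma_0\ge0$ be the largest imaginary part of a point in the spectrum of $\cM_k$. For $\gamma>\gamma_0$ and $\Im c=\gamma$, set
\[
[\zeta]^2=\gamma\int_0^\infty e^{-2\gamma s}\|\zeta(s)\|^2ds,\qquad\hat\zeta(c)=i\int_0^\infty e^{ics}\zeta(s)\,ds.
\]
Then $[\zeta]^2=(\gamma/2\pi)\int\|\hat\zeta\|^2\,d\Re c$, and $\hat\phi=R_k(c)(V-c)^{-1}h$. By Lemma \ref{l3.1.1}, and by \eqref{2.3.7} and Plancherel's theorem for the part of $h$ in $N_6$,
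\beq
\int_{|c|\le5\delta}\|\hat\phi\|_{1,k}^2\,d\Re c\le C_\ep\|h\|^2.
\label{3.3.1}
\eeq

Define $d$ by $\pa_sd+iVd=i\theta\phi$, $d(0)=0$. Then $\theta\zeta=e^{-isV}\theta h+\ep bd$, and $\hat d=\theta\hat\phi/(V-c)$. For all $c$ we have $\gamma\|\hat d\|^2\le C\|\hat\phi\|^2_{L^\infty}$, and for $|c|\ge5\delta$ we have $\|\hat d\|\le C\|\hat\zeta\|$. Hence
\beq
[d]+[\sigma]\le C_\ep\|h\|+C[\zeta].
\label{3.3.2}
\eeq
If $k\ne m$, then $a=0$. If $k=m$, we estimate $\hat a$ by \eqref{3.3.1} for $|c|\le5\delta$. For $|c|\ge5\delta$ we use \eqref{3.2.5}, which gives $|c\hat a|\le C(\|h\|+\ep\|\hat\sigma\|+\ep\|\hat\zeta\|)$. Thus $[a]\le C_\ep\|h\|+C\ep[\zeta]$.

Now apply Proposition \ref{p3.2.1} and \eqref{3.2.7} to $\Re(\zeta e^{ikx})$. We get
\[
[\zeta]\le\ep[\sigma]+C[a]+C_\ep\|h\|+C\sqrt\ep\,([\zeta]+[\sigma])\le C_\ep\|h\|+C\sqrt\ep\,[\zeta].
\]
So $[\zeta]\le C_\ep\|h\|$, uniformly in $\gamma>\gamma_0$. Since $\cM_k-V$ is compact, nonreal spectrum consists of eigenvalues. If $\gamma_0>0$, an eigenfunction would violate this bound as $\gamma\searrow\gamma_0$. Hence $\gamma_0=0$.

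The transpose of $\cM_k$ is $\cM_k^t=V-G_k\beta$. If $p(s)=e^{-is\cM_k^t}h'$, then $\beta p=e^{-is\cM_k}\beta h'$, and this controls $p$ outside $N_1$. Also $\theta p=e^{-isV}\theta h'+d$, with $d$ formed from $\beta p$ as above. So $[p]\le C_\ep\|h'\|$, by \eqref{3.3.2}. We finish as in \cite{Gom}. Taking $\gamma=1/s$,
\[
\Bigl|\int\zeta(s)h'\,dy\Bigr|=\frac1s\Bigl|\int_0^s\!\int\zeta(s')p(s-s')\,dy\,ds'\Bigr|\le e^2[\zeta][p]\le C_\ep\|h\|\,\|h'\|.
\]
This proves Theorem \ref{t2.3.1}(a).

\section{Nonlinear estimates}\label{c4}

We now assume the hypotheses of Theorem \ref{t2.3.1}(b), and set
\beq
A=\Bigl(\frac{\mu}{\lambda I}\Bigr)^{1/2},
\tag{4.1}
\eeq
where $I>0$ is the absolute constant in \eqref{5.1.1}. We may assume $A\le1$. The parameters are chosen in the following order: $\mu_0$ is small, so that $A$ is small; then $\ep\le A^8$ is small; then $T_*$ is large. All time scales below are at least $T_*$. Hence a gain of any positive power of the time scale absorbs a constant $C_\ep$.

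The data are constructed in \S\ref{c4s1}. In \S\ref{c4s2} we bound $\sigma$, and in \S\ref{c4s3} we show that the stream function is close to $\Phi$. The amplitude equation follows in \S\ref{c4s4}.

\subsection{Initial data}\label{c4s1}

Equation \eqref{1.1.4} has memory, so the data must record a suitable past. Let $T_1$ be large, and assume
\beq
0\le\nu\le\ep T_1^{-3}.
\label{4.1.1}
\eeq
Fix a smooth cutoff $0\le\psi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $L_0\ge4$ to be chosen in \S\ref{c5s2}, set
\beq
a(t)=At^{-2}\psi\bigl(|t|/(L_0T_1)\bigr),\qquad\Phi=2\varphi\Re(ae^{imx}),\qquad t\le-T_1.
\label{4.1.2}
\eeq
Let $\zeta$ solve \eqref{2.1.2} with $\nu=0$ and with $\phi=\Phi$ {\it prescribed}, starting from $\zeta=0$ in the far past. Then $w_*-\Omega\chi+\zeta$ is transported by a smooth area preserving flow.

\begin{lemma}\label{l4.1.1}
For $t\le-T_1$,
\beq
|\zeta|\le C\min\bigl(|t|^{-1},t^{-2}|V|^{-1}\bigr),\qquad
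\zeta=\frac{\beta\Phi}{V}+O(|t|^{-3})\ \text{ outside }N_1.
\label{4.1.3}
\eeq
Also $|\nabla\zeta|$ is bounded by a constant depending on $L_0$, but not on $T_1$.
\end{lemma}

\demo
Trajectories satisfy $\dot x=V+\Phi_y$, $\dot y=-\Phi_x$. So the total displacement $y-y_{\rm in}$ is $O(|t|^{-1})$. If $\Psi'=V$, the derivative of $\Psi+\Phi$ along a trajectory is $\Phi_t=O(|t|^{-3})$. Hence $\Psi(y)-\Psi(y_{\rm in})=O(t^{-2})$, and so $V(y)(y-y_{\rm in})=O(t^{-2})$. This gives the first estimate.

Outside $N_{1/2}$, the function $\beta(\Phi/V-\pa_x^{-1}\Phi_t/V^2)$ solves the equation for $\zeta$ with error $O(t^{-4})$. Integrating along trajectories gives the second estimate.

Finally, along trajectories, the derivative of $|\zeta_x|$ is at most $CT_1^{-2}(1+|\nabla\zeta|)$. Since $\pa_x$ is a Killing field, that of $|\nabla\zeta|$ is at most $C|\zeta_x|+CT_1^{-2}(1+|\nabla\zeta|)$. Apply Gronwall's inequality to $T_1|\zeta_x|+|\nabla\zeta|$, over a time $2L_0T_1$.
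\qed

We will choose a time $t_0\in[-2T_1,-T_1]$ in \eqref{4.2.6}. For $t\ge t_0$, we let $\zeta$ be the true solution to \eqref{2.1.2}, with $\phi=G\zeta$ and initial value $\zeta(t_0)$, and we define $a,\Phi,r$ by \eqref{3.2.4}. For $t<t_0$ we keep \eqref{4.1.2}, with $\phi=\Phi$, $r=0$, and $\nu$ replaced by $0$. At all times $\sigma=\theta\zeta/\ep$.

Given $\tau$ with $|\tau|\le T_1/2$, write
\[
T=T(t)=\tau-t,\qquad\tn{\phi}_t=\Bigl(\int_{-\infty}^t\tn{\phi(s)}^2ds\Bigr)^{1/2}.
\]
For the rest of \S\ref{c4} we assume that $T(t_*)\ge T_*$, and that, for $t\le t_*$,
\beq
\|a\|_{L^2(-\infty,t)}\le AT^{-3/2},\qquad\tn{r}_t\le AT^{-3/2}.
\label{4.1.4}
\eeq
Thus $\tn{\phi}_t\le CAT^{-3/2}$. Time integrals involving $a$ or $\phi$ will be estimated by the Cauchy--Schwarz inequality on dyadic intervals in $T$. The constants in what follows do not depend on $L_0$.

For $t\ge t_0$,
\[
\frac12\frac d{dt}\|\zeta\|^2+\nu\|\nabla\zeta\|^2=\langle\beta\phi_x,\zeta\rangle=\langle\phi_x\nabla\beta,\nabla\phi\rangle\le C\|\nabla\phi\|^2.
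\]
The maximum principle for (1.2) gives $\|\zeta\|_{L^\infty}\le C$, and $\|\nabla G\zeta\|_{L^\infty}\le C\|\zeta\|_{L^{15/7}}$. Together with \eqref{4.1.1} and \eqref{4.1.3}, these give, for all $t\le t_*$,
\beq
\|\zeta\|\le CT^{-3/2},\qquad\|\nabla\phi\|_{L^\infty}\le CT^{-7/5},\qquad\int_{-\infty}^t\nu\|\nabla\zeta\|\,ds\le CT^{-5/2}.
\label{4.1.5}
\eeq

\subsection{Estimates in the critical layers}\label{c4s2}

The function $\sigma$ is supported in $N_3$, and
\beq
\pa_t\sigma+V\sigma_x=H,\qquad H=\theta b\phi_x+\{\phi,\sigma\}+\nu\Delta\sigma+F,
\label{4.2.1}
\eeq
where $\ep F=-\zeta\{\phi,\theta\}+\nu[\theta,\Delta]\zeta$. By \eqref{4.1.5},
\beq
\int_{-\infty}^t\|F\|\,ds\le C_\ep T^{-19/10}.
\label{4.2.2}
\eeq

\begin{proposition}\label{p4.2.1}
For $t\le t_*$, we have $\|\sigma(t)\|+\tn{G\sigma}_t\le CAT^{-3/2}$.
\end{proposition}

\demo
Work on a time interval $\mathcal I=\{S\le T\le2S\}$. Let $E_0$ be the value of $\|\sigma\|$ at its left endpoint, and set
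\[
E=\sup_{\mathcal I}\|\sigma\|,\quad D=\int_{\mathcal I}\nu\|\nabla\sigma\|^2dt,\quad
\mathcal K^2=\int_{\mathcal I}\sum_{k\ne0}\int\frac{|k|\,|\tilde\sigma_k|^2}{k^2+\eta^2}\,d\eta\,dt,\quad B=AS^{-3/2}.
\]
By \eqref{2.3.6}, $\int_{\mathcal I}|\langle\theta b\phi_x,\sigma\rangle|\,dt\le CB\mathcal K$. The energy identity for \eqref{4.2.1}, with \eqref{4.2.2}, then gives
\beq
\max(E^2,D)\le E_0^2+CB(\mathcal K+E).
\label{4.2.3}
\eeq

Next we bound $\mathcal K$. The modes $|k|>S$ contribute at most $CE^2$ to $\mathcal K^2$. For $1\le|k|\le S$ we use the multiplier
\[
m_k(\eta)=\frac1k\Bigl(\arctan\frac\eta{|k|}-\arctan\frac\eta S\Bigr),\qquad|m_k|\le\frac2{|k|},\qquad|\eta m_k|\le\frac S{|k|}.
\]
The first arctangent is familiar from Couette flow \cite{BVW}. The second one allows us to absorb a $y$-derivative. Since $\pa_t\tilde\sigma_k-k\pa_\eta\tilde\sigma_k=\tilde H_k$, we have
\beq
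\frac d{dt}\int m_k|\tilde\sigma_k|^2d\eta+\int\frac{|k|\,|\tilde\sigma_k|^2}{k^2+\eta^2}\,d\eta
=\int\frac{S|\tilde\sigma_k|^2}{S^2+\eta^2}\,d\eta+2\Re\int m_k\overline{\tilde\sigma_k}\,\tilde H_k\,d\eta.
\label{4.2.4}
\eeq
Sum over $k$, and integrate over $\mathcal I$. The boundary terms and the first term on the right give $CE^2$. The terms $\theta b\phi_x$, $\nu\Delta\sigma$ and $F$ in $H$ give $CB\mathcal K$, $CD$ and $CBE$, respectively.

Write $\{\phi,\sigma\}=\pa_y(\phi_x\sigma)-\pa_x(\phi_y\sigma)$. By \eqref{2.1.4}, each Fourier coefficient satisfies $\|(\phi_x\sigma)_k\|\le C\tn{\phi}\,\|\sigma\|$. So the first part contributes at most
\[
C\int_{\mathcal I}\sum_k\frac S{|k|}\|(\phi_x\sigma)_k\|\,\|\sigma_k\|\,dt\le CSE^2\int_{\mathcal I}\tn{\phi}\,dt\le CAE^2.
\]
The second part contributes at most $CE^2\int_{\mathcal I}\|\nabla\phi\|_{L^\infty}dt\le CE^2$. Altogether,
\beq
\mathcal K^2\le C(E^2+D+B\mathcal K+BE).
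\label{4.2.5}
\eeq
From \eqref{4.2.3} and \eqref{4.2.5} we get $\mathcal K\le C(E+B)$, and then $E\le E_0+CB$. Since $\sigma=0$ in the far past, summation over dyadic intervals gives $E+\mathcal K\le CB$. By \eqref{2.3.6}, this controls the nonzero modes of $G\sigma$.

The zero mode satisfies $\pa_t\sigma_0=\pa_y(\phi_x\sigma)_0+\nu\Delta\sigma_0+F_0$. Using \eqref{2.1.4} again, together with \eqref{4.1.5}, we get
\[
\|\sigma_0(t)\|_{-1}\le C_\ep\int_{-\infty}^t\bigl(\tn{\phi}\,\|\zeta\|+\nu\|\nabla\zeta\|\bigr)ds\le C_\ep T^{-5/2}.
\]
This is smaller than what is needed.
\qed

The proposition applies in particular to the prescribed motion on $(-\infty,-T_1]$, with $\tau=0$. So we can choose $t_0\in[-2T_1,-T_1]$ such that
\beq
\|\sigma(t_0)\|_{-1}\le CT_1^{-2}.
\label{4.2.6}
\eeq
Then \eqref{4.1.3} gives $\|\zeta(t_0)\|_{-1}\le CT_1^{-2}$. It also gives
\beq
a(t_0)=a(t_0-)+O(\ep T_1^{-2}),\qquad\langle W\zeta(t_0),\zeta(t_0)\rangle=2|a(t_0)|^2+O(\ep T_1^{-4}).
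\label{4.2.7}
\eeq
Hence, by \eqref{3.2.6},
\beq
\cQ(\zeta(t_0))\le C\ep T_1^{-4}.
\label{4.2.8}
\eeq

\subsection{Estimates away from the critical layers}\label{c4s3}

\begin{proposition}\label{p4.3.1}
For $t\le t_*$, we have $\tn{r}_t\le C\sqrt\ep\,T^{-3/2}$.
\end{proposition}

\demo
For $t\ge t_0$, Proposition \ref{p3.2.1} gives
\beq
\frac{d\cQ}{dt}=-\langle\zeta^2,\{\phi,W\}\rangle+2\langle\zeta,\{\phi,K\zeta\}\rangle+2\nu\langle(W-K)\zeta,\Delta\zeta\rangle.
\label{4.3.1}
\eeq
Let $Z=\langle W\zeta,\zeta\rangle$, so that $Z\le\cQ_++C\|\nabla\phi\|^2$. By Young's inequality, $|W'|\le C_\ep(T^{1/3}W+T^{-1})$. By \eqref{4.1.5}, the first term in \eqref{4.3.1} is thus at most $C_\ep(T^{-16/15}Z+T^{-27/5})$.

By Ladyzhenskaya's inequality, \eqref{3.2.3} and Proposition \ref{p4.2.1}, the second term is at most
\[
2\|\zeta\|\,\|\nabla\phi\|_{L^4}\|\nabla K\zeta\|_{L^4}\le C\|\nabla\phi\|\,\|\zeta\|^2\le C\|\nabla\phi\|\,(\ep^2T^{-3}+Z).
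\]
Since $W\ge0$, integration by parts bounds the third term above by $C_\ep\nu\|\zeta\|^2\le C_\ep T^{-6}$.

Put $\omega=C_\ep T^{-16/15}+C\|\nabla\phi\|$. Then
\[
\int_{t_0}^t\omega\,ds\le1,\qquad\int_{t_0}^t\omega\|\nabla\phi\|^2ds\le C_\ep T^{-4-1/15},\qquad\int_{t_0}^t\|\nabla\phi\|T^{-3}ds\le CT^{-4}.
\]
Gronwall's inequality and \eqref{4.2.8} yield $\cQ\le C\ep T^{-4}$. Finally, $r=G(\zeta^o+\Delta\Phi)+\ep G\sigma$. The result follows from \eqref{2.1.4}, \eqref{3.2.7} and Proposition \ref{p4.2.1}.
\qed

\subsection{The amplitude equation}\label{c4s4}

\begin{proposition}\label{p4.4.1}
On $(t_0,t_*)$, with $N$ as in \eqref{1.1.4},
\beq
\ep^{-1}\dot a+\mu a=\lambda N[a]+e,\qquad\|e\|_{L^2(t_0,t)}\le C(A^4+\sqrt\ep)\,T^{-3/2}.
\label{4.4.1}
\eeq
\end{proposition}

\demo
We call a function of $t$ {\it negligible} if it satisfies the bound on $e$.

{\it Step 1.} For smooth $p$, integration by parts gives $|\langle\{\phi,\zeta\},p\rangle|\le C\|p\|_{C^2}\|\nabla\phi\|^2$. Take $p=\ell e^{-imx}$. By \eqref{2.1.2} and \eqref{3.2.5},
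\[
\ep^{-1}\dot a=im\int\sigma_m\varphi\,dy-im\int\zeta_mn\,dy+O\bigl(\ep^{-1}(\|\nabla\phi\|^2+\nu\|\zeta\|)\bigr).
\]
The last term is negligible. Also $\zeta_m=a\beta_0\varphi/V_0-\Delta_mr_m$, and \eqref{2.3.5} was chosen so that $\int\beta_0\varphi n/V_0\,dy$ equals $n_0=\operatorname{PV}\int\theta b\varphi^2/V_0\,dy$. Thus, by Proposition \ref{p4.3.1},
\beq
\ep^{-1}\dot a=im\int\sigma_m\varphi\,dy-imn_0a+\text{negligible}.
\label{4.4.2}
\eeq
In particular, $\|\dot a\|_{L^2(t_0,t)}\le C\ep T^{-3/2}$. Taking \eqref{4.1.2} and the jump \eqref{4.2.7} into account, we obtain
\beq
\|a-a(\cdot-v)\|_{L^2(-\infty,t)}\le C\ep(1+v)T^{-3/2},\qquad v\ge0.
\label{4.4.3}
\eeq

{\it Step 2.} We expand $\int\sigma_m\varphi\,dy$ by duality. Let $h(t)$ have $L^2$ norm $1$, with support in $\{S\le T\le2S\}\cap(t_0,t_*)$. Take $\theta_1\in C_0^\infty(N_4)$, equal to $1$ on $N_3$. Define $p_0,p_1,p_2$, vanishing after the support of $h$, by
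\[
-(\pa_t+V\pa_x)p_0=h\theta_1\varphi e^{-imx},\qquad-(\pa_t+V\pa_x)p_{j+1}=-\{\Phi,p_j\}.
\]
Each $p_j$ has only the modes $|k|\le3m$. Let $\Lambda=1+\log(T/S)$. Plancherel's theorem in the variable $V$ gives $\|\pa_y^ip_0\|\le CT^i$. Since $\int_t^{\tau-S}|a|T\,ds\le CA\Lambda$, induction gives
\beq
\|\pa_y^ip_j\|\le CT^i(A\Lambda)^j,\qquad i+j\le4.
\label{4.4.4}
\eeq
Moreover, the nonzero modes of $p_j$ satisfy
\beq
\|p_j\|_{L^2(\{S'\le T\le2S'\};H^{-1})}\le C\bigl(1+\log(S'/S)\bigr)^j,\qquad S'\ge S.
\label{4.4.5}
\eeq
For $j\ge1$ this follows from \eqref{2.3.7} and Minkowski's inequality. For $j=0$ it follows from \eqref{2.3.6}, because $\tilde p_0(\cdot,\eta)$ is the convolution of $h$ with a function bounded in $L^1$ uniformly in $\eta$.

Write $H=\theta b\Phi_x+\{\Phi,\sigma\}+H'$, with $H'=\theta br_x+\{r,\sigma\}+\nu\Delta\sigma+F$. By \eqref{4.2.1}, we have $\int\langle\{\Phi,\sigma\},p_j\rangle dt=\int\langle H,p_{j+1}\rangle dt$ for $j=0,1$. Hence
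\beq
\int h\int\sigma_m\varphi\,dy\,dt=\sum_{j=0}^2\int\langle\theta b\Phi_x+H',p_j\rangle\,dt-\int\langle\sigma,\{\Phi,p_2\}\rangle\,dt.
\label{4.4.6}
\eeq
By \eqref{4.4.4} and Proposition \ref{p4.2.1}, the last integral is at most $C\int AT^{-3/2}|a|T(A\Lambda)^2dt\le CA^4S^{-3/2}$.

Consider $H'$ on an interval $\{S'\le T\le2S'\}$. The term $\theta br_x$ is handled by \eqref{4.4.5}, and $F$ by \eqref{4.2.2}. By \eqref{2.1.4} and \eqref{4.4.4},
\[
|\langle\{r,\sigma\},p_j\rangle|\le CT\Lambda^j\|\sigma\|\,\tn{r},\qquad|\langle\nu\Delta\sigma,p_j\rangle|\le C\nu T^2\Lambda^j\|\sigma\|.
\]
By Proposition \ref{p4.3.1} and \eqref{4.1.1}, each of the four terms contributes at most $C\sqrt\ep\,(S')^{-3/2}(1+\log(S'/S))^2$. Summing over dyadic $S'\ge S$ gives $C\sqrt\ep\,S^{-3/2}$. It remains to compute the three terms in \eqref{4.4.6} that contain $\theta b\Phi_x$.

{\it Step 3.} The term $j=0$ contributes to $im\int\sigma_m\varphi\,dy$ the quantity
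\[
-m^2\int_0^\infty\Bigl(\int\theta b\varphi^2e^{-imVv}dy\Bigr)a(t-v)\,dv.
\]
The inner integral is $O((1+v)^{-6})$, since $V'\ne0$ on $N_3$. By \eqref{4.4.3} we may replace $a(t-v)$ by $a(t)$. The result is $(-\mu+imn_0+O(\ep))a$.

The term $j=1$ vanishes, since $p_1$ has only the modes $0$ and $-2m$.

The term $j=2$ is an integral over times $s_3<s_2<s_1<t$, at which the wave acts with wave numbers $k_3,k_2,k_1\in\{\pm m\}$ adding up to $m$. The $y$-integral has phase $e^{-imV\omega}$, where
\[
\omega=\begin{cases}
(t-s_1)-(s_2-s_3),&(k_1,k_2,k_3)=(m,m,-m),\\
(t-s_1)+(s_2-s_3),&(k_1,k_2,k_3)=(m,-m,m),\\
(t-s_1)+2(s_1-s_2)+(s_2-s_3),&(k_1,k_2,k_3)=(-m,m,m).
\end{cases}
\]
It is a sum of terms that are $O((1+|\omega|)^{-6})$ times a monomial of degree at most two. The monomial involves only $t-s_1$ in the first two cases, and $t-s_1$, $s_1-s_2$ in the third. So in the last two cases the kernel is bounded by $C(1+t-s_1)^{-2}(1+s_2-s_3)^{-2}$, and the contribution has $L^2$ norm $O(T^{-9/2})$.

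In the first case, the monomials of degree at most one contribute
\[
O\Bigl(\int_{-\infty}^t(1+t-s_1)\,|a(s_1)|\,T(s_1)^{-3}ds_1\Bigr)=O(T^{-3}),
\]
which is negligible. Degree two occurs only when both $y$-derivatives fall on the phase. Each bracket then yields the factor $im\varphi\cdot(-imV')(t-s_1)$. The contribution to $im\int\sigma_m\varphi\,dy$ is
\[
m^6\iiint(t-s_1)^2\,\Theta(\omega)\,a(s_1)a(s_2)\overline{a(s_3)}\,ds_3\,ds_2\,ds_1,\qquad
\Theta(\omega)=\int\theta b\varphi^4(V')^2e^{-imV\omega}dy.
\]
Here $s_3=s_1+s_2-t+\omega$, and $\omega<t-s_1$. By \eqref{4.4.3}, replacing $s_3$ by $s_1+s_2-t$ costs $O(\ep T^{-2})$. After that, extending the $\omega$-integral to $\RR$ costs $O(T^{-4})$. Since $m^6\int\Theta\,d\omega=\lambda+O(\ep)$, we obtain $\lambda N[a]$, up to a negligible term. Substituting into \eqref{4.4.2} gives \eqref{4.4.1}.
\qed

\section{Self-similar growth}\label{c5}

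The errors in \eqref{4.4.1} are small, but they do not decay relative to the solution as $T\to\infty$. We therefore need the self-similar amplitude to be an attractor, modulo its symmetries. The linear statement is given in \S\ref{c5s1}. In \S\ref{c5s2} we iterate it, adjusting the phase and the time $\tau$ at each step.

\subsection{Linearization about the self-similar amplitude}\label{c5s1}

On the region $1<R_1<R_2$, set
\beq
R_3=R_1+R_2-1,\qquad d\mathsf m=\frac{(R_1-1)^2}{(R_1R_2R_3)^2}\,dR_1\,dR_2,\qquad I=\int d\mathsf m.
\label{5.1.1}
\eeq
The substitution $R_j=T(s_j)/T(t)$ shows that $e^{i\vartheta}T^{-2}$ is a fixed point of $N/I$, for each $\tau$ and $\vartheta$. Write $z=e^{i\vartheta}T^{-2}(1+\alpha)$, and regard $\alpha$ as a function of $s=-\log T+\text{const}$. The part of $N[z]/I$ that is linear in $\alpha$ is $e^{i\vartheta}T^{-2}\cL\alpha$, where
\[
\cL\alpha(s)=\frac1I\int\bigl[\alpha(s-\log R_1)+\alpha(s-\log R_2)+\overline{\alpha(s-\log R_3)}\bigr]d\mathsf m.
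\]
Thus $\cL\alpha=\Xi_+*\Re\alpha+i\,\Xi_-*\Im\alpha$, with real kernels $\Xi_\pm$ supported in $[0,\infty)$. Their Laplace transforms are
\beq
\Sigma_\pm(p)=\frac1I\int\bigl(R_1^{-p}+R_2^{-p}\pm R_3^{-p}\bigr)d\mathsf m.
\label{5.1.2}
\eeq
The following is proved in \S\ref{c6}.

\begin{proposition}\label{p5.1.1}
We have $\Xi_\pm(0)=0$, and $\Xi_\pm(s)$ and their first two derivatives are $O(e^{-2s})$. In $\Re p\ge0$, the only zero of $1-\Sigma_+$ is $p=1$, and the only zero of $1-\Sigma_-$ is $p=0$. Both are simple.
\end{proposition}

These two zeros correspond to changing $\tau$ and $\vartheta$.

\begin{lemma}\label{l5.1.2}
There are absolute constants $\gamma\in(0,1/4)$ and $C$ with the following property. Suppose
\beq
\|\alpha\|_{L^2(s-1,s)}\le\eta e^{-\gamma s},\qquad s\le0,
\label{5.1.3}
\eeq
and $\alpha=\cL\alpha+h$ on $(0,s_*)$, where $s_*\le\log L$. Then there are real $c_\pm$, with $|c_\pm|\le C\eta$, such that
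\beq
\|\alpha-c_+e^s-ic_-\|_{L^2(s-1,s)}\le C\eta e^{-\gamma s}+C_L\|h\|_{L^2(0,s_*)},\qquad s\le s_*.
\label{5.1.4}
\eeq
\end{lemma}

\demo
By Proposition \ref{p5.1.1}, $\Sigma_\pm=O(|p|^{-2})$ in $\Re p\ge-1$. So we can choose $\gamma$ such that $1-\Sigma_\pm$ has no zeros in $-2\gamma\le\Re p<0$. The resolvent kernels have Laplace transforms $\Sigma_\pm/(1-\Sigma_\pm)$. Shifting the contour, we see that they equal a multiple of $e^s$ (for $+$) or of $1$ (for $-$), plus $O(e^{-2\gamma s})$. The values of $\alpha$ on $s<0$ act on $s>0$ as a forcing term of size $O(\eta e^{-2s})$. Convolving this term, and $h$, with the resolvent kernels gives \eqref{5.1.4}.
\qed

\subsection{Nonlinear instability}\label{c5s2}

We prove Theorem \ref{t2.3.1}(b). Set $z=a/A$. By (4.1), and since $\lambda\ge\lambda_0$ and $\ep\le A^8$, equation \eqref{4.4.1} becomes
\beq
(\ep\mu)^{-1}\dot z+z=N[z]/I+e',\qquad\|e'\|_{L^2(t_0,t)}\le CAT^{-3/2}.
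\label{5.2.1}
\eeq
We choose $L$ large, then $\eta$ small, then $L_0$ large. After that, $\mu_0$, $\ep$ and $T_*$ are chosen as in \S\ref{c4}, with $A\le\eta^2$.

We construct times $t_n$ and parameters $\tau_n,\vartheta_n$. Set $S_n=\tau_n-t_n$ and $z_n=e^{i\vartheta_n}(\tau_n-t)^{-2}$. At the $n$th step we write
\[
T=\tau_n-t,\qquad s=\log(S_n/T),\qquad z=z_n(1+\alpha).
\]
The inductive hypothesis is that \eqref{5.1.3} holds, and that \eqref{4.1.4} holds with strict inequalities for $t\le t_n$. We start at $t_0$, with $\tau_0=\vartheta_0=0$. By \eqref{4.1.2}, the hypothesis holds if $L_0$ is large. Note that $\|T^{-2}\|_{L^2(-\infty,t)}=T^{-3/2}/\sqrt3$, which leaves room in \eqref{4.1.4}.

Assume $S_n\ge2LT_*$. Let $s_*\le\log L$ be maximal such that \eqref{4.1.4} and $\|\alpha\|_{L^2(0,s_*)}\le\eta^{2/3}$ hold up to the time $s_*$. The trilinear form associated with $N$ is bounded pointwise by
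\[
\int_{-\infty}^t(t-s_1)^2|z'(s_1)|\,\|z''\|_{L^2(-\infty,s_1)}\|z'''\|_{L^2(-\infty,s_1)}\,ds_1,
\]
for arguments $z',z'',z'''$. Hence, for $-1\le s\le s_*$,
\[
N[z]/I=z_n(1+\cL\alpha)+O(C_L\eta^{4/3}T^{-2}).
\]
By Proposition \ref{p5.1.1}, $|\pa_s\cL\alpha|\le C_L$ there. So $y_n=z-z_n(1+\cL\alpha)$ satisfies
\[
(\ep\mu)^{-1}\dot y_n+y_n=e'+O(C_L\eta^{4/3}T^{-2})+O(C_LC_\ep T^{-3}).
\]
If $n=0$, integrate from $t_0$, where $|y_0|\le CT^{-2}$ by \eqref{4.2.7}. If $n\ge1$, integrate from $t_n-S_n>t_0$, where $|y_n|\le C_\ep T^{-3/2}$ by \eqref{4.1.5}; this initial value is damped by a factor $e^{-\ep\mu S_n}$ by the time $t_n$. In both cases,
\beq
\alpha=\cL\alpha+h\ \text{ on }(0,s_*),\qquad\|h\|_{L^2(0,s_*)}\le C_L\eta^{4/3}.
\label{5.2.2}
\eeq
Lemma \ref{l5.1.2} gives $\|\alpha\|_{L^2(0,s_*)}\le C_L\eta<\eta^{2/3}$. This and Proposition \ref{p4.3.1} improve both parts of \eqref{4.1.4}. Hence $s_*=\log L$.

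With $c_\pm$ as in Lemma \ref{l5.1.2}, set
\[
t_{n+1}=\tau_n-S_n/L,\qquad\tau_{n+1}=\tau_n-c_+S_n/2,\qquad\vartheta_{n+1}=\vartheta_n+c_-.
\]
For $t\le t_{n+1}$, we have $z_{n+1}=z_n(1+c_+e^s+ic_-+O(C_L\eta^2))$. The new logarithmic time is $s'=s-\log L+O(C_L\eta)$. By \eqref{5.1.4}, the new deviation $\alpha'$ satisfies
\[
\|\alpha'\|_{L^2(s'-1,s')}\le C\eta L^{-\gamma}e^{-\gamma s'}+C_L\eta^{4/3}\le\eta e^{-\gamma s'},\qquad s'\le0.
\]
This is \eqref{5.1.3}.

The numbers $S_n$ decrease geometrically, so $|\tau_{n+1}-\tau_j|\le C\eta S_j$ for $j\le n$. Consequently, on $[t_j,t_{j+1}]$ the ratio of $\tau_{n+1}-t$ to $\tau_j-t$ is $1+O(C_L\eta)$. The same holds on $(-\infty,t_0]$, with $j=0$. On $[t_j,t_{j+1}]$, the function $z$ is within $C_L\eta$ of $z_j$, in the relative $L^2$ sense above. Therefore \eqref{4.1.4} holds strictly with $\tau=\tau_{n+1}$, and the induction is complete.

The process stops at the first $n$ with $S_n<2LT_*$. By \eqref{5.1.3}, at some time in $(t_0,t_n)$ we have $|a|\ge A(LT_*)^{-2}/C$. Since $|a|\le C\|u-u_*\|_{L^2}$, this gives \eqref{1.1.2}, with $d_0$ independent of $T_1$ and $\nu$. Take $T_1=\ep^{1/3}\rho^{-2/3}$, so that \eqref{4.1.1} reads $\nu\le\rho^2$. Lemma \ref{l4.1.1} gives \eqref{1.1.1}. After a translation in time, Theorem \ref{main}(ii) follows.

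For (iii), take $\nu=0$, let $T_1\to\infty$, and translate time so that the last $\tau_n$ is $0$. By \eqref{4.1.4}, \eqref{4.1.5} and the closeness of $z$ to $z_j$, the estimates \eqref{1.1.3} hold uniformly, on intervals that exhaust $(-\infty,-2LT_*]$. The vorticities are uniformly bounded. So a subsequence of the velocities converges locally uniformly to a solution to (1.1) in the class of Yudovich \cite{Y}, and \eqref{1.1.3} passes to the limit. This completes the proof of Theorem \ref{t2.3.1}, and of Theorem \ref{main}.

\section{Appendix: Roots of the characteristic functions}\label{c6}

Here we prove Proposition \ref{p5.1.1}. In \S\ref{c6s1} we compute the kernels. In \S\ref{c6s2} we divide out the known zeros, and compare what is left with a quadratic polynomial.

\subsection{Explicit formulas}\label{c6s1}

Write $X=1-Y$. Holding $R_j=1/X$ fixed and integrating out the other variable by partial fractions, we find $\int R_j^{-p}d\mathsf m=\int_0^1X^{p+1}F_j(Y)\,dY$, where
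\beq
\begin{aligned}
F_1+F_2&=\frac2Y-\frac2Y\log(1+Y)+\frac{2(1-Y)}{Y^3}\log(1-Y^2),\\
F_3&=\frac{1-X^2+2X\log X}{(1+X)^3}.
\end{aligned}
\label{6.1.1}
\eeq
In particular,
\beq
I=\int_0^1XF_3\,dY=6\log2-\frac52-\frac{\pi^2}6=0.013949\ldots,\qquad71<\frac1I<72.
\label{6.1.2}
\eeq
Put $f_\pm=(F_1+F_2\pm F_3)/I$. Then $\Xi_\pm(s)=e^{-2s}f_\pm(1-e^{-s})$. The functions $f_\pm$ are analytic on $[0,1)$, and their strongest singularity at $Y=1$ is a multiple of $X\log X$.

Their Taylor coefficients at $Y=0$ are given by
\beq
If_n^\pm=\frac2{(n+2)(n+3)}\pm h_n+(-1)^n(n+1)(n+2)d_n,
\label{6.1.3}
\eeq
where
\[
d_n=2e_n-\frac{4e_n}{(n+1)^2},\qquad e_n=\frac1{(n+2)^2(n+3)},\qquad
h_n=\sum_{i=0}^{n-3}\binom{i+2}2\frac{2^{-i-2}}{(n-i)(n-i-1)}.
\]
Thus $f_0^\pm=f_1^\pm=0$, $If_2^-=1/3$ and $If_3^-=-5/24$. This proves the first assertion of Proposition \ref{p5.1.1}. For $n\ge5$ we have
\beq
h_n\ge\frac2{n(n-1)}\Bigl(1-\frac{n^2+n+2}{2^{n+1}}\Bigr)\ge\frac2{(n+2)(n+3)}.
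\label{6.1.4}
\eeq

Any product of factors $1/(n+c)$, $c>0$, is a moment sequence $u_n=\int_0^1v^nd\varsigma(v)$, with $\varsigma\ge0$. For such a sequence,
\beq
0\le\sum_{i\ge0}(-1)^iu_{n+i}\le u_n,\qquad\frac{u_n}4\le\sum_{i\ge0}(-1)^i(i+1)u_{n+i}\le u_n.
\label{6.1.5}
\eeq

Directly from \eqref{5.1.2}, $\Sigma_+(0)=3$ and $\Sigma_-(0)=\Sigma_-(-1)=1$. Differentiating $N[T^{-2}]=IT^{-2}$ in $\tau$ gives $\Sigma_+(1)=1$. Finally, set
\[
B_n(p)=\int_0^1X^{p+1}Y^n\,dY=\frac{n!}{(p+2)(p+3)\cdots(p+n+2)}.
\]
For $\Re p\ge0$ and $n\ge j$, the modulus of $(p+2)\cdots(p+j+2)B_n(p)$ is largest at $p=0$.

\subsection{Location of the roots}\label{c6s2}

We start with $\Sigma_+$. Let $\Pi(Y)=\sum\pi_nY^n$ solve $(X^3\Pi)'=-X^2f_+$, with $\Pi(0)=1$. Since $\Sigma_+(1)=1$, the function $X^3\Pi$ vanishes at $Y=1$. Integration by parts, and the recursion for the coefficients, give
\[
1-\Sigma_+(p)=(p-1)\sum_n\pi_nB_n(p),\qquad\pi_nB_n(0)=\sum_{j\ge n}\frac{f_j^+}{(j+1)(j+2)(j+3)}.
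\]
We have $\pi_0=1$, $\pi_1=3$, $\pi_2=6$. Setting $p=0$ shows that $\sum_{n\ge3}\pi_nB_n(0)=1/2$. By \eqref{6.1.3} and \eqref{6.1.5}, for $n\ge3$,
\[
\pi_nB_n(0)\ge-\frac{144}{(n+2)^2(n+3)^2}\ge-48\Bigl(\frac1{(n+2)^3}-\frac1{(n+3)^3}\Bigr).
\]
Hence $\sum_{n\ge3}|\pi_n|B_n(0)\le1/2+96/125<1.3$. For $\Re p\ge0$ it follows that
\beq
\Bigl|(p+2)(p+3)(p+4)\sum_n\pi_nB_n(p)-(p^2+10p+36)\Bigr|\le24\cdot1.3<36.
\label{6.2.1}
\eeq
The polynomial $p^2+10p+36$ has its zeros in $\Re p<0$, and its modulus is at least $36$ on the imaginary axis, hence on $\Re p\ge0$. So $\sum\pi_nB_n$ has no zero in $\Re p\ge0$.

We turn to $\Sigma_-$. Let $P(Y)=X^2\sum\gamma_nY^n$ solve $P''=-f_-$, with $P(0)=0$ and $P'(0)=1$. Since $\Sigma_-(0)=\Sigma_-(-1)=1$, we have $P(1)=P'(1)=0$. As before,
\[
1-\Sigma_-(p)=p(p+1)\sum_n\gamma_nB_n(p),\qquad\gamma_n=-\sum_{j\ge n}\frac{(j+1-n)f_j^-}{(j+1)(j+2)}.
\]
The recursion $\gamma_{n+2}-2\gamma_{n+1}+\gamma_n=-f_n^-/((n+1)(n+2))$ gives $\gamma_n=n$ for $n\le3$, and
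\[
\gamma_4=4-\frac1{36I}\in(2,2.03),\qquad\gamma_5=5-\frac{13}{288I}<1.8.
\]
For $n\ge5$, write $\gamma_n=\gamma_n'+\gamma_n''$, where $\gamma_n''$ is the contribution of the alternating term in \eqref{6.1.3}. By \eqref{6.1.4}, $\gamma_n'$ is nonnegative and decreasing. By \eqref{6.1.5},
\[
0\le(-1)^{n+1}\gamma_n''\le\frac{2e_n}I<0.37.
\]
In particular $\gamma_5'\le\gamma_5$. Thus $|\gamma_n|<2.2$ for all $n\ge4$. Since $\sum_{n\ge4}B_n(0)=1/5$, we obtain, for $\Re p\ge0$,
\beq
\Bigl|(p+2)\cdots(p+5)\sum_n\gamma_nB_n(p)-(p^2+13p+58)\Bigr|\le\frac{120\cdot2.2}5<58.
\label{6.2.2}
\eeq
As above, $|p^2+13p+58|\ge58$ on $\Re p\ge0$. So $\sum\gamma_nB_n$ has no zero there, and Proposition \ref{p5.1.1} is proved.

\begin{thebibliography}{CGLZ}

\bibitem[A]{A} V.~I.~Arnold, On an a priori estimate in the theory of hydrodynamical stability, Amer. Math. Soc. Transl. 79 (1969), 267--269.

\bibitem[BP]{BP} N.~Balmforth and C.~Piccolo, The onset of meandering in a barotropic jet, J. Fluid Mech. 449 (2001), 85--114.

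\bibitem[BGS]{BGS} C.~Bardos, Y.~Guo and W.~Strauss, Stable and unstable ideal plane flows, Chinese Ann. Math. Ser. B 23 (2002), 149--164.

\bibitem[BVW]{BVW} J.~Bedrossian, V.~Vicol and F.~Wang, The Sobolev stability threshold for 2D shear flows near Couette, J. Nonlinear Sci. 28 (2018), 2051--2075.

\bibitem[BBC]{BBC} H.~Berk, B.~Breizman, J.~Candy, M.~Pekker and N.~Petviashvili, Spontaneous hole-clump pair creation, Phys. Plasmas 6 (1999), 3102--3113.

\bibitem[BBP]{BBP} H.~Berk, B.~Breizman and M.~Pekker, Nonlinear dynamics of a driven mode near marginal stability, Phys. Rev. Lett. 76 (1996), 1256--1259.

\bibitem[CaM]{CaM} S.~Caprino and C.~Marchioro, On nonlinear stability of stationary Euler flows on a rotating sphere, J. Math. Anal. Appl. 129 (1988), 24--36.

\bibitem[CGLZ]{CGLZ} A.~Constantin, P.~Germain, Z.~Lin and H.~Zhu, The onset of instability for zonal stratospheric flows, arXiv:2503.14191.

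\bibitem[DM]{DM} Y.~Deng and N.~Masmoudi, Long-time instability of the Couette flow in low Gevrey spaces, Comm. Pure Appl. Math. 76 (2023), 2804--2887.

\bibitem[DL]{DL} R.~DiPerna and P.-L.~Lions, Global weak solutions of Vlasov--Maxwell systems, Comm. Pure Appl. Math. 42 (1989), 729--757.

\bibitem[DMc]{DMc} D.~Dritschel and M.~McIntyre, Multiple jets as PV staircases: the Phillips effect and the resilience of eddy-transport barriers, J. Atmos. Sci. 65 (2008), 855--874.

\bibitem[D]{D} T.~Dupree, Growth of phase-space density holes, Phys. Fluids 26 (1983), 2460--2481.

\bibitem[Gom]{Gom} A.~Gomilko, Conditions on the generator of a uniformly bounded $C_0$-semigroup, Funct. Anal. Appl. 33 (1999), 294--296.

\bibitem[HS]{HS} B.~Helffer and J.~Sj\"ostrand, \'Equation de Schr\"odinger avec champ magn\'etique et \'equation de Harper, Lecture Notes in Physics 345, Springer, 1989, 118--197.

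\bibitem[H]{H} F.~Hickernell, Time-dependent critical layers in shear flows on the beta-plane, J. Fluid Mech. 142 (1984), 431--449.

\bibitem[LMZ]{LMZ} H.~Li, N.~Masmoudi and W.~Zhao, A dynamical approach to the study of instability near Couette flow, Comm. Pure Appl. Math. 77 (2024), 2863--2946.

\bibitem[L]{L} Z.~Lin, Nonlinear instability of ideal plane flows, Int. Math. Res. Not. 2004, 2147--2178.

\bibitem[LZ]{LZ} Z.~Lin and C.~Zeng, Inviscid dynamical structures near Couette flow, Arch. Ration. Mech. Anal. 200 (2011), 1075--1097.

\bibitem[MZ]{MZ} N.~Masmoudi and W.~Zhao, Enhanced dissipation for the 2D Couette flow in critical space, Comm. Partial Differential Equations 45 (2020), 1682--1701.

\bibitem[T]{T} M.~Taylor, Euler equation on a rotating surface, with an appendix by J.~Marzuola and M.~Taylor, J. Funct. Anal. 270 (2016), 3884--3945.

\bibitem[Y]{Y} V.~Yudovich, Non-stationary flows of an ideal incompressible fluid, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

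\end{thebibliography}

\end{document}
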